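# Proper classifying spaces for outer automorphism groups of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ have cocompact classifying spaces for proper actions for every hyperbolic group $G$, whatever its torsion and its number of ends. The same holds when $G$ is hyperbolic relative to virtually polycyclic groups, and for the McCool subgroups of $\mathrm{Out}(G)$. The proof rests on a combination theorem for splittings over finite groups. We also remove the hypothesis of virtual torsion-freeness from the theorem of Guirardel and Levitt on free products.

## 1. Introduction and statement of results

By theorems of Stallings and Dunwoody, a finitely presented group $G$ splits over finite subgroups into pieces with at most one end. One would like to deduce finiteness properties of $\mathrm{Out}(G)$ from those of the pieces.

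Culler and Vogtmann [5] showed that $\mathrm{Out}(F_n)$ is VF: some finite index subgroup has a finite classifying space. Krstić and Vogtmann [17] treated virtually free groups. Guirardel and Levitt [8] built an outer space for free products. They proved that $\mathrm{Out}(G)$ is VF if $G$ is a torsion-free hyperbolic group or a limit group, and has finite virtual cohomological dimension if $G$ is hyperbolic and virtually torsion-free. They later extended the VF property to McCool groups of torsion-free groups hyperbolic relative to abelian subgroups [11]; see [1] for free-by-cyclic groups. For an arbitrary hyperbolic group, the best result we know of is Carette's theorem that $\mathrm{Out}(G)$ is finitely presented [4].

A hyperbolic group which is not residually finite was recently constructed in [23]. It follows that $\mathrm{Out}(G)$ need not be virtually torsion-free for $G$ hyperbolic (Remark 5.7), so a general statement must allow finite stabilizers.

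Say that a group $\Gamma$ has *type* $\underline F$ if there is a cocompact $\Gamma$-CW complex with finite stabilizers in which every finite subgroup has a contractible (in particular nonempty) fixed set. Such a group has type $F_\infty$, finite rational cohomological dimension, and finitely many conjugacy classes of finite subgroups. It is VF as soon as it is virtually torsion-free.

Given a family $\mathcal H$ of subgroups of $G$, the *McCool group* $\mathrm{Mc}(G,\mathcal H)\subset \mathrm{Out}(G)$ consists of the classes of automorphisms which agree on each $H\in\mathcal H$ with some inner automorphism of $G$. It equals $\mathrm{Out}(G)$ when $\mathcal H$ is empty.

**Theorem 5.5.** *Let $G$ be hyperbolic, or more generally hyperbolic relative to finitely many virtually polycyclic subgroups. Then $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ have type $\underline F$. So does $\mathrm{Mc}(G,\mathcal H)$, for every finite family $\mathcal H$ of finitely generated subgroups.*

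This says more than VF even for torsion-free hyperbolic groups and limit groups. For instance, it extends to finite subgroups Levitt's theorem [18] that $\mathrm{Out}(G)$ has finitely many conjugacy classes of torsion elements when $G$ is torsion-free hyperbolic. Degrijse and Souto [6] obtained type $\underline F$ for certain hyperbolic free products. Their examples show that one cannot require the dimension of the complex to be the virtual cohomological dimension.

**Corollary 5.6.** *If moreover $G$ is one-ended or virtually torsion-free, then $\mathrm{Out}(G)$ and the groups $\mathrm{Mc}(G,\mathcal H)$ are VF.*

For general free products, Theorem 5.2(ii) of [8] assumes that $\mathrm{Out}(G)$ is virtually torsion-free. We show that this is automatic.

**Theorem 4.4.** *Let $G=G_1*\dots*G_p*F_k$ be a Grushko decomposition of a finitely generated group. If all groups $G_i$ and $\mathrm{Aut}(G_i)$ are virtually torsion-free (resp. have finite virtual cohomological dimension, resp. are VF), then the same holds for $\mathrm{Out}(G)$.*

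When $p+k\ge3$, the groups $G_i$ and $\mathrm{Aut}(G_i)$ embed in $\mathrm{Out}(G)$ [8], so the first two implications are equivalences.

The proof of Theorem 5.5 follows the two-step plan of [8, 11]: reduce to one-ended groups by acting on a space of trees, then use the JSJ splitting. The difficulty is that type $\underline F$ does not pass to finite extensions, so we may never replace $\mathrm{Out}(G)$ by a finite index subgroup. We instead map each group that occurs, with virtually polycyclic kernel, onto a finite index subgroup of a product of wreath products.

Section 2 sets up this mechanism. Section 3 studies the space of trees. Section 4 contains the combination theorem (Theorem 4.3), which needs no hyperbolicity. Section 5 handles one-ended groups; this includes an analysis of McCool groups of polycyclic groups, based on the work of Baues and Grunewald [2].

## 2. Classifying spaces

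We write $Z(G)$ for the center of $G$ and $\mathrm{ad}_g$ for conjugation by $g$. The first two lemmas are standard; see [20, 21].

**Lemma 2.1.** *Let $X$ be a cocompact $\Gamma$-CW complex such that $X^F$ is contractible for every finite $F\subset\Gamma$. If all cell stabilizers have type $\underline F$, so does $\Gamma$.*

*Proof.* Let $E$ be any classifying space for proper actions of $\Gamma$. Then $X\times E$ is another one. It is built by attaching finitely many pieces $\Gamma\times_{\Gamma_\sigma}(D^n\times E)$, one for each orbit of cells $\sigma$ of $X$. As a $\Gamma_\sigma$-space, $E$ is homotopy equivalent to a cocompact proper complex. Replace the pieces one at a time, using equivariant cellular approximation. ∎

**Lemma 2.2.**

1. *Type $\underline F$ passes to finite index subgroups, finite direct products, and wreath products $\Gamma^n\rtimes S_n$.*
2. *If $\Gamma$ has type $\underline F$ and $F$ is a finite subgroup, then $N_\Gamma(F)/F$ has type $\underline F$.*
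3. *Suppose that $\Gamma$ maps onto a group $Q$ of type $\underline F$, and that preimages of finite subgroups of $Q$ have type $\underline F$. Then $\Gamma$ has type $\underline F$. This applies whenever the kernel is virtually polycyclic.*

*Proof.* Let $X$ be a cocompact model for $\Gamma$, which we may take to be the realization of a poset. For wreath products use $X^n$; the fixed set of a finite subgroup is a product of fixed sets in $X$, one for each orbit of coordinates. The rest of (1) is clear. For (2) use $X^F$. For (3), apply Lemma 2.1 to a model for $Q$, and recall that virtually polycyclic groups have type $\underline F$ [21]. ∎

**Lemma 2.3.** *Let $\Gamma$ act on a finite set $I$, with stabilizers $\Gamma_i$. Let $K_i\lhd\Gamma_i$ satisfy $K_{\gamma i}=\gamma K_i\gamma^{-1}$, and put $Q_i=\Gamma_i/K_i$. Assume that:*

- *each $Q_i$ has type $\underline F$;*
- *the image of $\bigcap_i\Gamma_i$ in $\prod_iQ_i$ has finite index;*
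- *$\bigcap_iK_i$ is virtually polycyclic.*

*Then $\Gamma$ has type $\underline F$.*

*Proof.* For each orbit $\Gamma i$, of cardinality $n$, a choice of coset representatives gives a homomorphism $\Gamma\to\Gamma_i^n\rtimes S_n\to Q_i^n\rtimes S_n$. The product of these maps over all orbits has kernel $\bigcap K_i$. On $\bigcap\Gamma_i$ it is the natural map to $\prod Q_i$, up to the isomorphisms $Q_{\gamma i}\simeq Q_i$ given by conjugation. Its image therefore has finite index, and Lemma 2.2 applies. ∎

We shall use three known families of groups of type $\underline F$.

**(a)** *Groups hyperbolic relative to virtually polycyclic subgroups.* By [22], a relatively hyperbolic group acts cocompactly on a complex with finite or parabolic stabilizers, in which finite subgroups have contractible fixed sets. Lemma 2.1 applies.

**(b)** *Arithmetic subgroups of a $\mathbb Q$-group $\mathbf S$ with semisimple identity component.* The Borel–Serre bordification of the symmetric space is a cocompact model [3, 14]. It is natural under $\mathbb Q$-automorphisms of $\mathbf S^\circ$, so $\mathbf S$ need not be connected.

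**(c)** *Extended mapping class groups of orientable hyperbolic surfaces of finite type.* We recall the argument of Ji and Wolpert [15], to make clear that it allows orientation-reversing classes. Finite subgroups have contractible fixed sets in Teichmüller space, by Nielsen realization and uniqueness of geodesics. For small $\varepsilon$, the curves of length $\ell_\gamma\le\varepsilon$ at a given point are disjoint, so their lengths are among a set of Fenchel–Nielsen coordinates. A partition of unity then gives an invariant vector field $\xi$ with $\xi(\log\ell_\gamma)=1$ wherever $\ell_\gamma\le\varepsilon$. By Mumford compactness one may flow until the systole reaches $\varepsilon$. This retracts Teichmüller space equivariantly onto its thick part, a cocompact manifold with corners.

## 3. The deformation space

Let $G$ be finitely generated, and let $\mathcal H=\{H_1,\dots,H_m\}$ be a possibly empty family of infinite finitely generated subgroups. A splitting is *relative to* $\mathcal H$ if every $H_j$ is elliptic. We say that $G$ is *one-ended relative to* $\mathcal H$ if it has no nontrivial relative splitting over a finite group.

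In a relative splitting over finite groups, each conjugate of $H_j$ fixes a unique vertex. The conjugates fixing a vertex $v$ form finitely many $G_v$-conjugacy classes, and we denote by $\mathcal H_v$ a set of representatives. Suppose that an automorphism preserves $G_v$ and equals $\mathrm{ad}_g$ on some $H\in\mathcal H_v$. Then $gHg^{-1}$ fixes both $v$ and $gv$, so $g\in G_v$. Thus representatives of elements of $\mathrm{Mc}(G,\mathcal H)$ which preserve $G_v$ induce elements of $\mathrm{Mc}(G_v,\mathcal H_v)$.

We need a known relative form of Stallings' theorem (compare [13]).

**Lemma 3.1.** *Let $G$ be normal of finite index in $\hat G$. If $G$ splits over a finite group relative to all $\hat G$-conjugates of the $H_j$, then $\hat G$ splits over a finite group relative to $\mathcal H$.*

*Proof.* Let $X$ be a Cayley graph of $\hat G$, with a cone added over each coset $gH_j$. It maps $G$-equivariantly to the tree of the given splitting. Only finitely many edges of $X$ have an image crossing a given edge of the tree. Hence $X$ has a set of vertices $C$ with finite coboundary, such that $C$ and its complement are infinite.

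By Dunwoody's theorem [7], there is such a set $C$ whose $\hat G$-translates are nested. These translates define a $\hat G$-tree, to which the vertex set of $X$ maps equivariantly. In particular the $H_j$ are elliptic. The stabilizer of $C$ permutes its coboundary, so edge stabilizers are finite.

If $\hat G$ fixed a point, then after replacing $C$ by its complement if necessary, distinct translates of $C$ would be disjoint. But $C$ contains infinitely many elements of $\hat G$, so its stabilizer would be infinite. ∎

In the rest of this section we assume that $G$ is not virtually cyclic, that it is not one-ended relative to $\mathcal H$, and that its finite subgroups have order at most $M$.

We consider minimal $G$-trees with finite edge stabilizers, relative to $\mathcal H$, up to equivariant isomorphism. We forbid vertices of degree 2 and allow inversions, subdividing when a graph of groups is needed. Let $\mathcal D=\mathcal D(G,\mathcal H)$ be the set of such trees in which every $G_v$ is one-ended relative to $\mathcal H_v$.

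By Linnell's accessibility theorem, $\mathcal D$ is nonempty; it is the relative Stallings–Dunwoody deformation space [10, §2.5]. All its trees have the same infinite vertex stabilizers. Let $G_1,\dots,G_p$ represent their conjugacy classes.

Order $\mathcal D$ by collapses. The realization $|\mathcal D|$ is the spine of the corresponding space of metric trees, so it is contractible by [9, §6]. The group $\Gamma=\mathrm{Mc}(G,\mathcal H)$ acts on it.

Every vertex of $T\in\mathcal D$ is the center of three attracting ends of hyperbolic elements. A collapse map within $\mathcal D$ preserves such centers. Hence *an equivariant collapse map, or isomorphism, between two trees of $\mathcal D$ is unique.* In particular, if $\alpha\in\mathrm{Aut}(G)$ preserves $T$, there is a unique automorphism $f_\alpha$ of $T$ with $f_\alpha(gx)=\alpha(g)f_\alpha(x)$.

**Proposition 3.2.** *Every finite subgroup $F\subset\Gamma$ has a contractible fixed set in $|\mathcal D|$.*

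The idea of viewing the fixed set as a deformation space is taken from [9, §8]; see also [17].

*Proof.* The center of $G$ is finite and acts trivially on our trees, so we may view them as $\mathrm{Inn}(G)$-trees. Let $\hat G\subset\mathrm{Aut}(G)$ be the preimage of $F$, and let $\hat{\mathcal H}$ be the image of $\mathcal H$ in $\mathrm{Inn}(G)$. Since $F\subset\Gamma$, the groups of $\hat{\mathcal H}$ have the same conjugates in $\hat G$ as in $\mathrm{Inn}(G)$. By Lemma 3.1, the pair $(\hat G,\hat{\mathcal H})$ satisfies our standing assumptions.

If $F$ fixes $T\in\mathcal D$, the maps $f_\alpha$ define the unique extension of the action to $\hat G$. The resulting tree is in $\mathcal D(\hat G,\hat{\mathcal H})$, because a splitting of $\hat G_v$ induces one of $G_v$. Conversely, a tree of $\mathcal D(\hat G,\hat{\mathcal H})$ is minimal as a $G$-tree. It lies in $\mathcal D$ by Lemma 3.1, applied to the vertex stabilizers, and it is fixed by $F$.

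By uniqueness, a collapse between two $F$-fixed trees is $\hat G$-equivariant. Thus $|\mathcal D|^F=|\mathcal D(\hat G,\hat{\mathcal H})|$, which is contractible. ∎

**Proposition 3.3.** *If each $G_i$ has finitely many conjugacy classes of finite subgroups, then $\Gamma$ acts cocompactly on $|\mathcal D|$.*

*Proof.* Given $T\in\mathcal D$, subdivide the inverted edges and set
$$\chi=\sum_v\frac1{|G_v|}-\sum_e\frac1{|G_e|},$$
summing over the vertices and unoriented edges of $T/G$, with $1/\infty=0$. An edge $e$ of $T/G$ can be collapsed within $\mathcal D$ only if its endpoints are distinct and one of them has group $G_e$. Such a collapse preserves $\chi$. As $|\mathcal D|$ is connected, $\chi$ is independent of $T$.

Write $-\chi=\sum_v c_v$, where
$$c_v=\frac12\sum_{o(e)=v}\frac1{|G_e|}-\frac1{|G_v|}.$$
Let $n_v$ be the valence of $v$ in $T/G$. If $G_v$ is infinite, then $c_v\ge n_v/2M$. Otherwise $c_v=(d_v-2)/(2|G_v|)$, where $d_v\ge n_v$ is the degree in $T$. This vanishes at subdivision points and is at least $n_v/6M$ elsewhere. Every edge has an endpoint which is not a subdivision point, so $T/G$ has at most $6M|\chi|$ edges.

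Identify each infinite vertex group with some $G_i$, using a conjugation in $G$. All other vertex and edge groups have order at most $M$, and a finite group has finitely many embeddings in $G_i$ up to conjugacy. So only finitely many graphs of groups occur, up to isomorphisms inducing inner automorphisms of the $G_i$. Such an isomorphism yields an automorphism of $G$ which carries one tree to the other and is a conjugation on each $G_i$. Its class lies in $\Gamma$.

Hence $\mathcal D/\Gamma$ is finite. Each tree has finitely many collapses, so there are finitely many orbits of simplices. ∎

## 4. The action of Out(G)

### 4.1. The combination theorem

**Definition.** The pair $(G,\mathcal H)$ is *tame* if $Z(G)$ is finitely generated, $\mathrm{Mc}(G,\mathcal H)$ has type $\underline F$, and the preimage in $\mathrm{Aut}(G)$ of every finite subgroup of $\mathrm{Mc}(G,\mathcal H)$ has type $\underline F$.

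By Lemma 2.2(3), both $G$ and the full preimage of $\mathrm{Mc}(G,\mathcal H)$ in $\mathrm{Aut}(G)$ then have type $\underline F$.

Let $E$ be a $G$-set with finite stabilizers and finitely many orbits. Consider the pairs $(\alpha,f)$, where $\alpha\in\mathrm{Aut}(G)$ represents an element of $\mathrm{Mc}(G,\mathcal H)$ and $f$ is a permutation of $E$ with $f(ge)=\alpha(g)f(e)$. Let $L(G,\mathcal H,E)$ be the group of these pairs, modulo the normal subgroup of pairs $(\mathrm{ad}_g,g)$. It is a version of Levitt's group $\mathrm{PMCG}^\partial$ [18] in which the boundary components may be permuted.

**Lemma 4.1.** *If $(G,\mathcal H)$ is tame, then $L=L(G,\mathcal H,E)$ has type $\underline F$.*

*Proof.* Let $I=E/G$, and choose a point $e_i$ in each orbit. If $\alpha(G_{e_i})=g_iG_{e_i}g_i^{-1}$ for all $i$, then $f(ge_i)=\alpha(g)g_ie_i$ defines a pair $(\alpha,f)$. Since $G$ has finitely many conjugacy classes of finite subgroups, the image of $L$ in $\mathrm{Mc}(G,\mathcal H)$ has finite index. By Lemma 2.2 it suffices to treat the preimage $L_F$ of a finite subgroup $F$ of this image. We apply Lemma 2.3 to the action of $L_F$ on $I$.

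Let $\hat G\subset\mathrm{Aut}(G)$ be the preimage of $F$, and let $C_i$ be the image of $G_{e_i}$ in $\mathrm{Inn}(G)$. The group $W_i=N_{\hat G}(C_i)/C_i$ has type $\underline F$. An element of $L_F$ fixing $i$ has a representative $(\alpha,f)$ with $f(e_i)=e_i$, unique up to $G_{e_i}$. Sending it to the class of $\alpha$ defines a homomorphism to $W_i$. Its kernel $K_i$ consists of the classes of pairs $(\mathrm{id},f)$ with $f$ trivial on $Ge_i$. These kernels are permuted by conjugation, as required.

An element of $\bigcap K_i$ is represented by a pair $(\mathrm{id},f)$ such that $f$ acts on each orbit as a central element of $G$. So $\bigcap K_i$ is a quotient of $Z(G)^I$, which is finitely generated and abelian.

Given elements $c_i\in Z_G(G_{e_i})$, put $f(ge_i)=gc_i^{-1}e_i$. The image of $(\mathrm{id},f)$ in $W_i$ is the class of $\mathrm{ad}_{c_i}$. It remains to check that the image of $Z_G(G_{e_i})$ has finite index in $N_{\hat G}(C_i)$, or equivalently in $N_{\mathrm{Inn}(G)}(C_i)$. If $\mathrm{ad}_g$ normalizes $C_i$, then $g$ normalizes $G_{e_i}Z(G)$. The torsion elements of this last group form a finite subgroup containing $G_{e_i}$. So the elements centralizing $G_{e_i}$ have finite index among such $g$. ∎

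**Proposition 4.2.** *In the setting of Section 3, let $T\in\mathcal D$. If $(G_v,\mathcal H_v)$ is tame whenever $G_v$ is infinite, then the stabilizer $\Gamma_T$ of $T$ in $\Gamma$ has type $\underline F$.*

*Proof.* Subdivide $T$ barycentrically. For a vertex $v$, let $E_v$ be the set of incident edges and $L_v=L(G_v,\mathcal H_v,E_v)$. This group is finite if $G_v$ is finite, and has type $\underline F$ otherwise by Lemma 4.1.

An element of $\Gamma_T$ preserving the orbit of $v$ has a representative $\alpha$ with $f_\alpha(v)=v$, unique up to $G_v$. Restriction to $G_v$ and $E_v$ gives a homomorphism to $L_v$. Its kernel $K_v$ depends only on the orbit of $v$, and conjugation permutes these kernels. We apply Lemma 2.3 to the vertex set of $T/G$.

*The image in $\prod L_v$ has finite index.* There are finitely many $G_v$-orbits of pairs consisting of an edge $e\in E_v$ and an ordering of $G_e$. Let $(\alpha,f)$ represent an element of the finite index subgroup of $L_v$ fixing each of these orbits. For $e\in E_v$ there is then $g_e\in G_v$ such that $f(e)=g_ee$ and $\alpha=\mathrm{ad}_{g_e}$ on $G_e$.

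Choosing orbit representatives, we get an element $g_e$ for each oriented edge of $T/G$ issuing from $v$. Put $g_e=1$ for the other oriented edges. In the path group of the graph of groups, apply $\alpha$ to $G_v$, the identity to the other vertex groups, and send each edge $e$ to $g_e\,e\,g_{\bar e}^{-1}$. This respects the relations and defines an automorphism of $G$ preserving $T$, as in [18, §2]. It has the prescribed image in $L_v$ and trivial image in the other factors. Its class lies in $\Gamma$, since it acts as a conjugation on each group of each $\mathcal H_w$.

*The group $\bigcap K_v$ is finite.* Let $\alpha$ represent an element of it. For each vertex $w$ of $T$, the map $f_\alpha$ agrees on the star of $w$ with some $h_w\in G$. Fix a vertex $v$ and an edge $e\in E_v$, and normalize $\alpha$ so that $h_v=1$. If $w,w'$ are adjacent, then $h_w^{-1}h_{w'}$ fixes the edge between them. So $h_w$ lies in a finite set independent of $\alpha$, namely the product of the edge stabilizers along $[v,w]$.

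For $s\in G$ we have $\alpha(s)e=f_\alpha(se)=h_{sv}se$, so $\alpha(s)\in h_{sv}sG_e$. As $G$ is finitely generated, there are finitely many possibilities for $\alpha$. ∎

**Theorem 4.3.** *Let $G$ be finitely generated, and let $\mathcal H$ be a finite family of infinite finitely generated subgroups. Suppose that $G$ is the fundamental group of a finite graph of groups with finite edge groups, relative to $\mathcal H$. Suppose that every infinite vertex group $G_v$ is one-ended relative to $\mathcal H_v$, with $(G_v,\mathcal H_v)$ tame. Then $(G,\mathcal H)$ is tame.*

*Proof.* This is clear if $G$ is a vertex group or is virtually cyclic. Otherwise $Z(G)$ is finite. The vertex groups have finitely many conjugacy classes of finite subgroups, so all of Section 3 applies.

A simplex of $|\mathcal D|$ is a chain of collapses of some tree $T$, and its stabilizer has finite index in $\Gamma_T$. By Propositions 3.2, 3.3 and 4.2, Lemma 2.1 shows that $\Gamma$ has type $\underline F$.

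Let $\hat G\subset\mathrm{Aut}(G)$ be the preimage of a finite subgroup $F\subset\Gamma$. It acts cocompactly, with finite edge stabilizers, on the subdivision of a tree $T\in\mathcal D^F$. Suppose that $\hat G_v$ is infinite, and consider the restriction map $\hat G_v\to\mathrm{Aut}(G_v)$. Its kernel contains $Z(G_v)/Z(G)$ with finite index. Its image is the preimage of a finite subgroup of $\mathrm{Mc}(G_v,\mathcal H_v)$. So $\hat G_v$ has type $\underline F$, and Lemma 2.1, applied to the tree, gives the same for $\hat G$. ∎

### 4.2. Free products

**Theorem 4.4.** *Let $G=G_1*\dots*G_p*F_k$ be a Grushko decomposition of a finitely generated group. If all groups $G_i$ and $\mathrm{Aut}(G_i)$ are virtually torsion-free (resp. have finite virtual cohomological dimension, resp. are VF), then the same holds for $\mathrm{Out}(G)$.*

*Proof.* By [5] we may assume $p\ge1$ and $p+k\ge2$. Let $(*)$ be the property of being torsion-free (resp. of having finite cohomological dimension, resp. a finite classifying space). It is stable under extensions and finite index subgroups.

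By [8, §§4–5], $\mathrm{Out}(G)$ acts cocompactly on the contractible spine of outer space. A tree $T$ of this space has trivial edge stabilizers and a vertex $v_i$ with stabilizer $G_i$; let $n_i$ be its valence in $T/G$. The outer automorphisms preserving $T$ and acting trivially on $T/G$ form a group
$$\prod_i\bigl(G_i^{n_i-1}\rtimes\mathrm{Aut}(G_i)\bigr).\tag{1}$$
To read the $i$-th component, choose representatives $e_1,\dots,e_{n_i}$ of the $G_i$-orbits of edges at $v_i$, and a representative $\alpha$ such that $f_\alpha$ fixes $v_i$ and $e_1$. Then record $\alpha|_{G_i}$ and the elements $a_l\in G_i$ with $f_\alpha(e_l)=a_le_l$.

Choose a normal finite index subgroup $A_i\subset\mathrm{Aut}(G_i)$ and a characteristic finite index subgroup $N_i\subset G_i$, both satisfying $(*)$, with $\mathrm{ad}(N_i)\subset A_i$. Put $\bar G_i=G_i/N_i$, and let $R$ be the normal closure of the $N_i$. Then $\bar G=G/R=\bar G_1*\dots*\bar G_p*F_k$ embeds in
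$$G^+=(\bar G_1\times\langle z_1\rangle)*\dots*(\bar G_p\times\langle z_p\rangle)*F_k,$$
where each $z_i$ has order 3. The element $z_i$ keeps track of $v_i$ even when $\bar G_i$ is trivial.

Let $\mathrm{Aut}'(G)$ be the finite index subgroup of automorphisms $\alpha$ with $\alpha(G_j)=g_jG_jg_j^{-1}$ for all $j$. Such an $\alpha$ induces $\bar\alpha\in\mathrm{Aut}(\bar G)$. Extend $\bar\alpha$ to $G^+$ by $\alpha^+(z_j)=\bar g_jz_j\bar g_j^{-1}$. As $g_j$ is unique up to right multiplication by $G_j$, this defines a homomorphism $\mathrm{Aut}'(G)\to\mathrm{Aut}(G^+)$.

The group $G^+$ is virtually free of rank at least 2, so $\mathrm{Aut}(G^+)$ has a torsion-free subgroup $B$ of finite index [8, Lemma 5.4]. Let $\Delta_i$ be the image in $\mathrm{Out}(G)$ of
$$\Lambda_i=\{\alpha\in\mathrm{Aut}'(G):\ \alpha(G_i)=G_i,\ \alpha|_{G_i}\in A_i,\ \alpha^+\in B\}.$$
Then $\Delta=\bigcap\Delta_i$ has finite index in $\mathrm{Out}(G)$. We claim that the stabilizer of any $T$ in $\Delta$ lies in the subgroup $\prod_i(N_i^{n_i-1}\rtimes A_i)$ of (1).

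Let $\alpha\in\Lambda_i$ preserve $T$. Since $R$ is generated by elliptic elements, $\bar T=T/R$ is a tree. It is locally finite, and $\bar G$ acts freely on its edges. The map $f_\alpha$ induces an automorphism $\bar f$ of $\bar T$ fixing $\bar v_i$.

Some power $\bar f^r$ fixes all the $\bar v_j$, an edge $e$, and the translates of $e$ by a finite generating set of $\bar G$. This forces $(\alpha^r)^+=1$. As $B$ is torsion-free, $\alpha^+=1$. Hence $\bar\alpha=1$ and $\bar g_j\in\bar G_j$, so $\bar f$ fixes the orbits of the $\bar v_j$ pointwise.

These orbits span $\bar T$. Otherwise, a vertex farthest from their convex hull would be terminal, and would lift to a terminal vertex of the minimal tree $T$. So $\bar f$ is the identity.

Thus $\alpha$ acts trivially on $T/G$, and $f_\alpha$ moves each edge at $v_i$ by an element of $R\cap G_i=N_i$. After composing $\alpha$ with conjugation by an element of $N_i$, we may assume that $f_\alpha$ fixes $e_1$. The $i$-th component therefore lies in $N_i^{n_i-1}\rtimes A_i$, which proves the claim.

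Each simplex stabilizer in $\Delta$ now has finite index in a group $\prod_i(N_i^{n_i-1}\rtimes A_i)$, so it satisfies $(*)$. A group acting cocompactly on a contractible complex with such stabilizers satisfies $(*)$; for torsion-freeness, recall that an element of prime order has a fixed point. ∎

## 5. Applications

For a group $P$ and a family $\mathcal H=\{H_1,\dots,H_m\}$, let $\widetilde M(P,\mathcal H)\subset P^m\rtimes\mathrm{Aut}(P)$ be the subgroup of tuples $(x_1,\dots,x_m,\alpha)$ such that
$$x_j\alpha(h)x_j^{-1}=h\qquad\text{for all }j\text{ and all }h\in H_j.\tag{2}$$
It maps onto $\mathrm{Mc}(P,\mathcal H)$.

**Lemma 5.1.** *Let $P$ be finitely generated and virtually torsion-free. Let $\bar P=P/K$, with $K$ finite and characteristic. The map $\mathrm{Out}(P)\to\mathrm{Out}(\bar P)$ has finite kernel, and sends $\mathrm{Mc}(P,\mathcal H)$ onto a finite index subgroup of $\mathrm{Mc}(\bar P,\bar{\mathcal H})$.*

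*Proof.* Let $S\subset P$ be torsion-free and characteristic of finite index. Then $P$ is the fiber product of $\bar P$ and the finite group $P/S$ over $\bar P/\bar S$. This gives the first assertion.

Consider the tuples in $\widetilde M(\bar P,\bar{\mathcal H})$ such that all $x_j$ lie in $\bar S$, and $\alpha$ preserves $\bar S$ and is trivial on $\bar P/\bar S$. They form a finite index subgroup. Each of them lifts to $\widetilde M(P,\mathcal H)$, using the elements $(x_j,1)$ and the automorphism $(\alpha,\mathrm{id})$ of the fiber product. ∎

### 5.1. Orbifold groups

Let $V$ map with finite kernel onto $O=\pi_1(\Sigma)$, where $\Sigma$ is a compact hyperbolic 2-orbifold, possibly with boundary and mirrors. The *boundary subgroups* of $V$ are the preimages of those of $O$. Let $\mathrm{Out}_\partial(V)$ be the group of outer automorphisms permuting their conjugacy classes.

**Proposition 5.2.** *$\mathrm{Out}_\partial(V)$ has type $\underline F$.*

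*Proof.* The kernel of $V\to O$ is the maximal finite normal subgroup, so it is characteristic. The group $V$ is virtually torsion-free, since a finite central extension of a free or surface group splits over a finite index subgroup. By Lemmas 5.1 and 2.2 we may assume $V=O$.

Let $S\subset O$ be a characteristic finite index subgroup corresponding to an orientable surface cover. Its centralizer in $O$ is trivial. Hence $O$ embeds in $\mathrm{Aut}(S)$, and restriction identifies $\mathrm{Aut}(O)$ with the normalizer of $O$ in $\mathrm{Aut}(S)$. The boundary subgroups of $S$ and of $O$ determine one another. So $\mathrm{Out}_\partial(O)=N(F)/F$, where $F=O/S$ and the normalizer is taken in $\mathrm{Out}_\partial(S)$. This last group is the extended mapping class group. We conclude by (c) and Lemma 2.2(2). ∎

### 5.2. Polycyclic groups

Call a group of rational points of a linear algebraic $\mathbb Q$-group *arithmetic* if it is commensurable with the integer points of its Zariski closure. This property is preserved by intersection with $\mathbb Q$-subgroups, by images under $\mathbb Q$-morphisms, and by semidirect products for algebraic actions [24, §4.1].

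Let $P$ be virtually polycyclic with no nontrivial finite normal subgroup. Let $U$ be its Fitting subgroup, and $A$ the kernel of $\mathrm{Aut}(P)\to\mathrm{Aut}(P/U)$. We use the following results of Baues and Grunewald [2, Theorems 1.3 and 1.4, §§3–4].

- There are linear algebraic $\mathbb Q$-groups $\mathbf P$ and $\mathbf A$, with $P\subset\mathbf P(\mathbb Q)$ and $\mathrm{Aut}(P)\subset\mathbf A(\mathbb Q)$. The action of $\mathrm{Aut}(P)$ on $P$ extends to an algebraic action of $\mathbf A$ on $\mathbf P$ by automorphisms, defined over $\mathbb Q$.
- The group $U$ is unipotent in $\mathbf P$, hence arithmetic. The group $A$ is arithmetic.
- A finite index subgroup of $\mathrm{Aut}(P)$ lies in $\mathbf A(\mathbb Z)$, and $A\cdot\mathrm{Inn}(P)$ has finite index in $\mathrm{Aut}(P)$.

**Proposition 5.3.** *Let $P$ be virtually polycyclic, and $\mathcal H$ a finite family of subgroups. Every subgroup $Q\subset\mathrm{Out}(P)$ commensurable with $\mathrm{Mc}(P,\mathcal H)$ has type $\underline F$.*

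*Proof.* By Lemma 5.1 we may assume that $P$ has no nontrivial finite normal subgroup.

The group $U^m\rtimes A$ is normal in $P^m\rtimes\mathrm{Aut}(P)$, with virtually solvable quotient. It is arithmetic in the sense above, inside $\mathbf P^m\rtimes\mathbf A$. Equations (2) define a $\mathbb Q$-subgroup of $\mathbf P^m\rtimes\mathbf A$, so $\widetilde M(P,\mathcal H)\cap(U^m\rtimes A)$ is arithmetic. Projecting to $\mathbf A$, we see that the preimage of $\mathrm{Mc}(P,\mathcal H)$ in $\mathrm{Aut}(P)$ has an arithmetic normal subgroup with virtually solvable quotient.

Let $\tilde Q\subset\mathrm{Aut}(P)$ be the preimage of $Q$, and $\mathbf G$ its Zariski closure. By commensurability, some finite index subgroup $\tilde Q_1\subset\tilde Q\cap\mathbf G^\circ$ has an arithmetic normal subgroup $N$ with $\tilde Q_1/N$ virtually solvable. Let $\mathbf R$ be the solvable radical of $\mathbf G^\circ$, and let $\pi:\mathbf G\to\mathbf S=\mathbf G/\mathbf R$ be the projection.

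The Zariski closure of $\pi(N)$ is normal in the connected semisimple group $\mathbf S^\circ$, with solvable quotient. It therefore equals $\mathbf S^\circ$, and $\pi(N)$ is commensurable with $\mathbf S(\mathbb Z)$. On the other hand, $\tilde Q$ is virtually contained in $\mathbf G(\mathbb Z)$, so $\pi(\tilde Q)$ is virtually contained in $\mathbf S(\mathbb Z)$. Thus $\pi(\tilde Q)$ is an arithmetic subgroup of $\mathbf S$. It has type $\underline F$ by (b).

The subgroup $\pi(\mathrm{Inn}(P))$ is virtually solvable and normal in the Zariski dense group $\pi(\tilde Q)$, so it is finite. Hence $Q$ maps onto the group $\pi(\tilde Q)/\pi(\mathrm{Inn}(P))$, which has type $\underline F$. The kernel is a quotient of $\tilde Q\cap\mathbf R$. This group is virtually a solvable subgroup of some $GL_n(\mathbb Z)$, so it is virtually polycyclic by Mal'cev's theorem. Lemma 2.2(3) applies. ∎

### 5.3. Relatively hyperbolic groups

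Let $\mathcal C$ be the class of groups hyperbolic relative to a finite family $\mathcal P$ of virtually polycyclic subgroups. As usual, we may discard the virtually cyclic members of $\mathcal P$. The remaining ones are one-ended, hence elliptic in all splittings over finite groups. Their conjugates are exactly the maximal virtually polycyclic subgroups which are not virtually cyclic, so they are permuted by every automorphism.

**Proposition 5.4.** *Let $G\in\mathcal C$ be one-ended relative to a finite family $\mathcal H$ of infinite finitely generated subgroups. Then $(G,\mathcal H)$ is tame.*

*Proof.* If $G$ is virtually polycyclic, use Proposition 5.3. Otherwise $G$ is non-elementary, and $Z(G)$ is finite.

The group $\mathrm{Aut}(G)$ acts on the Bowditch boundary of $G$. A subgroup $\hat G$ containing $\mathrm{Inn}(G)$ with finite index acts as a geometrically finite convergence group, with virtually polycyclic parabolic subgroups. So $\hat G\in\mathcal C$ by [25], and $\hat G$ has type $\underline F$ by (a).

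It remains to study $\Gamma=\mathrm{Mc}(G,\mathcal H)$. Let $T$ be the canonical JSJ tree over virtually cyclic and parabolic subgroups, relative to $\mathcal P\cup\mathcal H$ [10, §3]. It depends only on the set of conjugates of these subgroups, so it is $\Gamma$-invariant.

Let $I$ be the set of vertices of $T/G$ whose group is either maximal parabolic, or flexible quadratically hanging (QH). The QH groups are of the kind considered in Proposition 5.2. The group $\Gamma$ acts on $I$, and restriction defines homomorphisms $\rho_v:\Gamma_v\to\mathrm{Out}(G_v)$ whose kernels are permuted by conjugation.

By [10, Theorems 4.3 and 4.6], there is a finite index subgroup $\Gamma^1\subset\Gamma$, acting trivially on $T/G$, with the following properties.

- The kernel of $(\rho_v)_{v\in I}$ on $\Gamma^1$ is virtually the group of twists of $T$. This is a quotient of a finite product of virtually cyclic or parabolic groups.
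- The image is a product $\prod_{v\in I}M_v$. If $G_v$ is parabolic, $M_v$ is its McCool group with respect to a finite family, made of the incident edge groups and groups coming from $\mathcal H$. If $G_v$ is QH, $M_v$ has finite index in $\mathrm{Out}_\partial(G_v)$.

So $\bigcap\ker\rho_v$ is virtually polycyclic, and $M_v$ has finite index in $Q_v=\rho_v(\Gamma_v)$. By Lemma 2.3, we need only check that each $Q_v$ has type $\underline F$.

For parabolic vertices this is Proposition 5.3. At a QH vertex, relative one-endedness implies that every boundary component is used [12, §5.1]. The boundary subgroups are therefore the maximal virtually cyclic subgroups of $G_v$ containing an incident edge group or a conjugate of some $H_j$. Hence $Q_v\subset\mathrm{Out}_\partial(G_v)$, with finite index, and Proposition 5.2 applies. ∎

**Theorem 5.5.** *If $G\in\mathcal C$, then $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ have type $\underline F$. So does $\mathrm{Mc}(G,\mathcal H)$, for every finite family $\mathcal H$ of finitely generated subgroups.*

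*Proof.* By (a), $G$ has finitely many conjugacy classes of finite subgroups. Adding finite groups to $\mathcal H$ therefore replaces the McCool group by a finite index subgroup, so we may assume that all groups of $\mathcal H$ are infinite.

By Linnell's accessibility theorem, $G$ has a possibly trivial relative splitting over finite groups in which each $G_v$ is one-ended relative to $\mathcal H_v$. The groups $G_v$ are relatively quasiconvex [10, §3], so they belong to $\mathcal C$. By Proposition 5.4 and Theorem 4.3, the pair $(G,\mathcal H)$ is tame. The statements about $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ follow by taking $\mathcal H$ empty. ∎

**Corollary 5.6.** *If $G\in\mathcal C$ is one-ended or virtually torsion-free, then $\mathrm{Out}(G)$ and the groups $\mathrm{Mc}(G,\mathcal H)$ are VF.*

*Proof.* It suffices to show that $\mathrm{Out}(G)$ is virtually torsion-free. It is finite if $G$ is virtually cyclic. If $G$ is one-ended, it is residually finite by a theorem of Levitt and Minasyan [19]. Having finitely many conjugacy classes of finite subgroups by Theorem 5.5, it is then virtually torsion-free.

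Suppose that $G$ has infinitely many ends and is virtually torsion-free. A torsion-free normal subgroup of finite index has trivial center, so by [8, Corollary 5.5] we may assume $G$ torsion-free. Its non-cyclic Grushko factors $G_i$ are one-ended and belong to $\mathcal C$. If $G_i$ is virtually polycyclic, then $\mathrm{Aut}(G_i)$ virtually embeds in some $GL_n(\mathbb Z)$. Otherwise $\mathrm{Inn}(G_i)\simeq G_i$ is torsion-free and $\mathrm{Out}(G_i)$ is virtually torsion-free. In both cases $\mathrm{Aut}(G_i)$ is virtually torsion-free, and Theorem 4.4 applies. ∎

**Remark 5.7.** The corollary does not extend to all hyperbolic groups. By Kapovich and Wise [16], the example in the preprint [23] implies that some hyperbolic group $K$ is not virtually torsion-free. Let $G=K*\langle t\rangle$. The automorphisms fixing $K$ and sending $t$ to $tk$, for $k\in K$, form a copy of $K$ in $\mathrm{Out}(G)$. So $\mathrm{Out}(G)$ has type $\underline F$ but is not VF. None of the proofs above depends on [23].
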